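\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\numberwithin{prop}{section}

\begin{document}
\title{Semiclassical nodal estimates without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$. We consider nonzero real solutions of
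\begin{equation}\label{eq:sch}
(-h^2\Delta_g+V(x)-E)u=0
\end{equation}
as $h\to0$, and their nodal sets $Z_u=\{u=0\}$. When $g$ and $V$ are real analytic and $E\to E_0>\min V$, Jin \cite{J} used semiclassical Cauchy estimates to prove
\begin{equation}\label{eq:jin}
ch^{-1}\le \HH^{n-1}(Z_u)\le Ch^{-1}.
\end{equation}
For $V=0$ this is the theorem of Donnelly and Fefferman \cite{DF} on Yau's conjecture. We ask how much analyticity the upper bound needs.

On surfaces it needs none. Theorem \ref{th:surf} gives \eqref{eq:jin} for every smooth metric and every \emph{Lipschitz} potential, with no condition on turning points or forbidden regions. It also strengthens the upper bound, which is the case $p=1$ of
\begin{equation}\label{eq:lp}
\int_M\Big(h^{-1}\HH^1\big(Z_u\cap B(x,h)\big)\Big)^p\,dx\le C_p,\qquad 1\le p<2 .
\end{equation}
This range of $p$ is optimal.

In every dimension $n\ge3$, analyticity cannot be weakened to \emph{any} Gevrey class $G^s$, $s>1$. Theorem \ref{th:gev} gives a potential $V\in G^s$ on the round sphere $S^n$ and solutions of \eqref{eq:sch}, with $E=1$ and $h=h_j\to0$, such that
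\begin{equation}\label{eq:power}
\HH^{n-1}(Z_{u_j})\ge h_j^{-1-c_n(1-1/s)},\qquad c_n>0 .
\end{equation}
It gives the same conclusion for $V=0$ and a $G^s$ metric on $S^n$. Hezari \cite{He} proved the upper bound $Ch^{-s}$ for such metrics; see also Li \cite{Li} for Denjoy--Carleman classes. Thus the optimal exponent for $G^s$ metrics exceeds $1$ by an amount comparable to $s-1$ as $s\to1$. We do not find its exact value, and we do not decide whether \eqref{eq:jin} can fail in a quasianalytic class.

Section \ref{sec:dp} bounds the $p$-th mean of the doubling index at scale $h$ in the plane, and Section \ref{sec:surf} derives \eqref{eq:lp} from it. For $V=0$ and $p=1$, \eqref{eq:lp} is the recent theorem of OpenAI \cite{O1}, and we follow the method of that paper. Subharmonic limits of tilted norms, the subtraction of affine parts and the persistence of large growth all come from \cite{O1}, whose Carleman argument already allows a coefficient of either sign. We add the higher moments and the Lipschitz potentials, and give the proofs in full. The passage from doubling to length goes back to Donnelly--Fefferman \cite{DF2}, Dong \cite{Do} and Roy-Fortin \cite{RF}.

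Sections \ref{sec:wt} and \ref{sec:gev} prove \eqref{eq:power} and contain the main new ideas. For smooth metrics and $V=0$, Logunov proved the lower bound in \eqref{eq:jin} and a polynomial upper bound \cite{L1,L2}. OpenAI showed that the upper bound in \eqref{eq:jin} fails for some $C^\infty$ metrics, by an unbounded factor in dimensions three and four \cite{O2} and by a power in dimensions at least five \cite{O3}. So \eqref{eq:power} extends the power loss to dimensions three and four, to every Gevrey class, and to potentials on a fixed analytic manifold.

We use the general scheme of \cite{O2,O3}: corrugate a weight by radial wells, glue random WKB packets under it to a spherical harmonic, correct the coefficients, and preserve sign changes by making the eigenvalue simple. Two steps are different. Our weight is exactly self-similar (Proposition \ref{pr:cell}), which gives a power gain in three variables. Our correction (Proposition \ref{pr:corr}) is found by duality among localized band-limited functions, and not by dividing by the quasimode and its gradient. This gives Gevrey bounds, and it works with the potential alone.

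We write $\|u\|_X$ for the $L^2(X)$ norm, $\Av_X$ for the average over $X$, and $B_r=B(0,r)$. Sections \ref{sec:wt} and \ref{sec:gev} are independent of Sections \ref{sec:dp} and \ref{sec:surf}, also in their notation.

\section{Doubling property in the plane}\label{sec:dp}

Let $\lambda\ge1$, and let $u\in L^2(B_4)$ be a nonzero real solution of
\begin{equation}\label{eq:loc}
\Delta u+qu=0\ \text{ in }B_4\subset\R^2,\qquad q\text{ real},\quad |q|,|\nabla q|\le\lambda^2 .
\end{equation}
By unique continuation $u$ vanishes on no disc. For $b\in\R^2$ and a square $Q\subset Q_0=[-\frac12,\frac12)^2$ with center $x_Q$ and side $r_Q$, put
\[
N(Q,b)=\frac1{r_Q}\log\frac{\|e^{-b\cdot x}u\|_{B(x_Q,4r_Q)}}{\|e^{-b\cdot x}u\|_{B(x_Q,r_Q)}},\qquad N(Q)=N(Q,0).
\]
Clearly
\begin{equation}\label{eq:untilt}
N(Q)\le N(Q,b)+5|b|.
\end{equation}

\begin{thm}\label{th:dp}
For $1<p<2$ there are an integer $A\ge100$ and a constant $C$, depending only on $p$, with the following property. If $N(Q_0)\le\lambda$ and $Q_0$ is divided into equal squares $Q$ of side $A^{-K}\ge1/\lambda$, then
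\[
\sum_Q|Q|\,N(Q)^p\le C\lambda^p .
\]
\end{thm}

\subsection{Carleman estimates and subharmonic limits}

The following lemma and its proof are in \cite{O1} for smooth coefficients. We include the argument to show that Lipschitz coefficients suffice.

\begin{lem}\label{le:lim}
Let $U_j,q_j$ be real, with $\Delta U_j+q_jU_j=0$ in $B_4$. Let $b_j\in\R^2$, $S_j\to\infty$ and $G_j=S_j+|b_j|$, and assume
\[
\|q_j\|_\infty=o(G_j^2),\qquad\|\nabla q_j\|_\infty=o(S_jG_j),\qquad\|e^{-b_j\cdot x}U_j\|_{B_4}\le1 .
\]
After passing to a subsequence, there is a function $F\le0$, subharmonic or identically $-\infty$, such that
\begin{equation}\label{eq:lim}
\begin{split}
\limsup S_j^{-1}\log\|e^{-b_j\cdot x-S_j\psi}U_j\|_X&\le\max_X(F-\psi),\\
\liminf S_j^{-1}\log\|e^{-b_j\cdot x-S_j\psi}U_j\|_O&\ge\sup_O(F-\psi)
\end{split}
\end{equation}
for all continuous $\psi$, compact $X\subset B_4$ and open $O\subset B_4$.
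\end{lem}

\begin{proof}
We may assume that $\ell(B)=\lim S_j^{-1}\log\|e^{-b_j\cdot x}U_j\|_B\in[-\infty,0]$ exists for each rational open disc $B\subset B_4$. Then $F(x)=\inf_{B\ni x}\ell(B)$ is upper semicontinuous. We get \eqref{eq:lim} by covering $X$ with finitely many small discs, and by shrinking a disc to a point of $O$. We may also assume $b_j/G_j\to b$ and $S_j/G_j\to d$, where $|b|+d=1$.

It remains to exclude a finite local maximum of $F-\psi$ at a point $x_0$, where $\psi$ is a quadratic polynomial whose Hessian $H$ has negative trace. Adding $\eps|x-x_0|^2$ to $\psi$, we may take the maximum to be strict. We first show that at any such maximum $e:=b+d\nabla\psi(x_0)$ vanishes.

Suppose $e\ne0$. Put $\varphi=b_j\cdot x+S_j\psi$ and $v=c_j\chi e^{-\varphi}U_j$, where $\chi$ is a cutoff to a small neighborhood of $x_0$ and $c_j$ makes $\|v\|=1$. We drop the index $j$. The conjugated operator $e^{-\varphi}(\Delta+q)e^\varphi$ is the sum of
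\[
P_+=\Delta+|\nabla\varphi|^2+q,\qquad P_-=2\nabla\varphi\cdot\nabla+\Delta\varphi .
\]
For any fixed cutoff $\theta$, Caccioppoli's inequality gives $\|\theta e^{-\varphi}\nabla U\|\le CG\|e^{-\varphi}U\|_{\supp\theta}$. With \eqref{eq:lim}, this shows that $\|\nabla v\|\le CG$, that $v$ and $\nabla v/G$ tend to zero in $L^2$ outside every neighborhood of $x_0$, and that $\|(P_++P_-)v\|=o(G)$. Integration by parts gives
\begin{multline}\label{eq:carl}
\|(P_++P_-)v\|^2=\|P_+v\|^2+\|P_-v\|^2\\
-4S\int\big(H(\nabla v,\nabla v)+H(\nabla\varphi,\nabla\varphi)v^2\big)-2\int(\nabla\varphi\cdot\nabla q)v^2 .
\end{multline}
The last term is $o(SG^2)$, so $\|P_\pm v\|=O(S^{1/2}G)=o(G^2)$. The bound for $P_-v$ gives $\|e\cdot\nabla v\|=o(G)$, and pairing $P_+v$ with $v$ gives $\|\nabla v\|/G\to|e|$. Since $e^\perp$ is a line, the first integral in \eqref{eq:carl} is $(|e|^2\tr H+o(1))G^2$. The right side is therefore at least $cSG^2$, a contradiction.

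Thus $e=0$, which forces $d>0$. Let $\tau$ be a unit eigenvector of $H$ with negative eigenvalue. For small $t>0$, the function $F-\psi+t\tau\cdot x$ has a finite local maximum at a point $x_t$ with $\tau\cdot(x_t-x_0)\ge0$. By what we just proved, $\nabla\psi(x_t)-t\tau=-b/d=\nabla\psi(x_0)$. Hence $t=\tau\cdot H(x_t-x_0)\le0$, again a contradiction.
\end{proof}

We also use a standard consequence of the Riesz decomposition and the $L^1_{\rm loc}$ compactness of subharmonic functions \cite[Theorem 4.1.9]{H1}. If $F\le0$ is subharmonic in $B_{7/2}$ and $\max_{\overline B_1}F\ge-1$, then there is a positive measure $\sigma$ on $B_3$ such that, with an absolute constant,
\begin{equation}\label{eq:riesz}
F=F_0+\int\log|\cdot-y|\,d\sigma(y),\qquad \|F\|_{L^1(B_3)}+\sigma(B_3)+\|F_0\|_{C^2(B_2)}\le C .
\end{equation}

\subsection{Subdivision}

The children of a square are the $A^2$ equal squares into which it divides.

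\begin{lem}\label{le:sub}
There are $A\ge100$ and $T,C_0\ge1$, depending only on $p$, such that the conditions
\begin{equation}\label{eq:valid}
s\ge N(Q,b),\qquad s\ge T/r_Q+\lambda r_Q,\qquad|b|+s\ge T\lambda
\end{equation}
imply the following.

(i) $N(Q)\ge|b|-C_0s$.

(ii) Each child $Q'$ has a vector $b'$ with $|b'-b|\le C_0s$, and $A^{-2}\sum_{Q'}N(Q',b')^p\le(s/2)^p$.
\end{lem}

\begin{proof}
The choice of $A$ and $C_0$ below uses only \eqref{eq:riesz}. Suppose there is a counterexample for each $T=j$. Rescale $Q$, of side $r$, to $Q_0$, and put $b_j=rb$ and $S_j=rs\ge j$. The rescaled potential satisfies
\[
|q_j|\le\lambda^2r^2\le G_j^2/j^2,\qquad|\nabla q_j|\le\lambda^2r^3\le S_jG_j/j .
\]
Normalize the rescaled solution by $\|e^{-b_j\cdot x}U_j\|_{B_4}=1$. The limit $F$ of Lemma \ref{le:lim} has $\max_{\overline B_1}F\ge-1$, so \eqref{eq:riesz} applies.

Choose a disc of radius $\frac12$ in $B_3$ on which $b_j\cdot x\ge2|b_j|$. It contains one of finitely many fixed discs of radius $\frac14$, and $\sup F\ge-C$ on each of these. So $\|U_j\|_{B_4}\ge e^{2|b_j|-CS_j}$ for large $j$, while $\|U_j\|_{B_1}\le e^{|b_j|}$. This gives (i) for large $j$.

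Let $\ell=1/A$ and let $x'$ be the center of a rescaled child. Let $\xi$ be the gradient at $x'$ of $F_0+\int_{|y-x'|>8\ell}\log|\cdot-y|\,d\sigma(y)$. Then $|\xi|\le CA$, and we take $b'=b+s\xi$. By \eqref{eq:lim},
\begin{align*}
\limsup\frac{\ell N(Q',b')}s&\le\max_{\overline B(x',4\ell)}(F-\xi\cdot x)-\Av_{B(x',\ell)}(F-\xi\cdot x)\\
&\le C\ell^2+C\int\frac{\ell^2\,d\sigma(y)}{\ell^2+|y-x'|^2}.
\end{align*}
Here Taylor's formula handles $F_0$ and the points $|y-x'|>8\ell$. For the other $y$, the maximum of $\log|x-y|$ is at most $\log12\ell$ and its average is at least $\log\ell-\frac12$.

Since $p>1$, the sum over $x'$ of the $p$-th powers of the last kernel is bounded independently of $A$ and $y$. Minkowski's inequality gives
\[
\Big(A^{-2}\sum N(Q',b')^p\Big)^{1/p}\le\big(C_pA^{1-2/p}+o(1)\big)s .
\]
As $p<2$, we can fix $A$ with $C_pA^{1-2/p}<\frac12$. Then (ii) also holds for large $j$, a contradiction.
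\end{proof}

A \emph{grid square} is a descendant of $Q_0$ of generation at most $K$. Lemma \ref{le:sub} with $b=0$ and $s=N(Q)+2T\lambda$, together with \eqref{eq:untilt}, gives
\begin{equation}\label{eq:step}
N(Q')\le C(N(Q)+\lambda)
\end{equation}
for each child $Q'$ of a grid square $Q$. Call a grid square \emph{low} if $N(Q)\le5T\lambda$. Let $X(Q)$ be the set of points of $Q$ that lie in no low square contained in $Q$. Let $\mathcal N(x)$ be the value of $N$ on the square of generation $K$ containing $x$.

\begin{lem}\label{le:desc}
There is $C_1$ such that for every grid square $Q$:

(i) $\int_{X(Q)}\mathcal N^p\le C_1(N(Q)+\lambda)^p|Q|$;

(ii) if $|b|\ge C_1(N(Q,b)+\lambda)$ for some $b$, then $|X(Q)|\ge|Q|/2$.
\end{lem}

\begin{proof}
For $x\in Q$, let $Q=Q^0\supset Q^1\supset\cdots$ be the successive grid squares containing $x$, with sides $r_k$. Start from $b_0=b$ and put $s_k=N(Q^k,b_k)+T/r_k+\lambda r_k$. Stop if $|b_k|+s_k<T\lambda$ or if $Q^k$ has generation $K$. Otherwise \eqref{eq:valid} holds and Lemma \ref{le:sub} supplies $b_{k+1}$. Set $s_k=0$ after the stopping index. In $L^p(Q,dx/|Q|)$,
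\[
\|s_{k+1}\|_p\le\tfrac12\|s_k\|_p+T/r_{k+1}+\lambda r_{k+1}.
\]
Since $1/\lambda\le r_k\le1$, the sum $\Sigma=\sum_k s_k$ satisfies
\[
\|\Sigma\|_p\le2N(Q,b)+8T\lambda,\qquad|b_k-b|\le C_0\Sigma .
\]

For (i) take $b=0$. By \eqref{eq:untilt}, a square with $|b_k|+s_k<T\lambda$ is low. So on $X(Q)$ the chain reaches generation $K$, and $\mathcal N\le6C_0\Sigma$ there.

For (ii), if $C_1$ is large then $C_0\Sigma\le|b|/4$ on at least half of $Q$. At these points $|b_k|\ge3|b|/4$, so \eqref{eq:valid} holds through generation $K$. Lemma \ref{le:sub}(i) gives $N(Q^k)\ge|b|/2>5T\lambda$ for every $k$.
\end{proof}

\begin{lem}\label{le:seed}
There is an integer $J>5T$, depending only on $p$, with the following property. Let $Q$ be a grid square with parent $\hat Q$, such that $N(\hat Q)\le J\lambda\le N(Q)$ and $B(x_Q,5r_Q)\subset Q_0$. Then some set $E_Q\subset B(x_Q,5r_Q)$ with $|E_Q|\ge\frac12A^{-2J}|Q|$ meets no low square of side at most $A^{-J}r_Q$.
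\end{lem}

\begin{proof}
Suppose there is a counterexample for every large $J=j$. Its generation is at most $K-j$, since otherwise $E_Q=Q$ works. Rescale $\hat Q$ to $Q_0$, normalize the norm on $B_4$, and apply Lemma \ref{le:lim} with $b_j=0$ and $S_j=j\lambda r_{\hat Q}$. We may assume that $Q$ becomes a fixed child, with center $x'$. The two inequalities for $N$ show that $F\not\equiv-\infty$ and that $F$ is not constant on $B(x',5/A)$.

Since $F\in W^{1,1}_{\rm loc}$, it is differentiable in the $L^1$ sense almost everywhere \cite[\S6.1]{EG}. So there are $y\in B(x',5/A)$ and $\xi\ne0$ with
\[
\Av_{B(y,t)}|F(x)-F(y)-\xi\cdot(x-y)|=o(t).
\]
Let $x^*$ be the center of the square of side $t=A^{-m}$ containing $y$ in the rescaled grid. The submean inequality gives
\[
\max_{\overline B(x^*,4t)}(F-\xi\cdot x)-\sup_{B(x^*,t)}(F-\xi\cdot x)=o(t).
\]
Fix $m$ so that this is less than $t|\xi|/(2C_1)$ and the square lies in $B(x',5/A)$. For large $j$ it corresponds to a grid square $Q^*$ in the original scale. By \eqref{eq:lim}, Lemma \ref{le:desc}(ii) applies to $Q^*$ with $b=j\lambda\xi$. Then $E_Q=X(Q^*)$ works, a contradiction.
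\end{proof}

\subsection{Proof of Theorem \ref{th:dp}}

Let $D$ be a low square. Let $\mathcal U(D)$ consist of the maximal grid squares in $D$ with $N\ge J\lambda$. Let $\mathcal L(D)$ consist of the maximal ones among the low squares lying at least $J$ generations below a member of $\mathcal U(D)$. Put $D^\circ=D\setminus\bigcup\mathcal L(D)$. We claim that
\begin{equation}\label{eq:pack}
\int_{D^\circ}\mathcal N^p\le C\lambda^p|D|,\qquad|D^\circ|\ge c|D| .
\end{equation}
This proves the theorem: $Q_0$ is low, and the sets $D^\circ$ obtained by iterating $\mathcal L$ from $Q_0$ partition $Q_0$.

On $D\setminus\bigcup\mathcal U(D)$ we have $\mathcal N<J\lambda$. By \eqref{eq:step}, $N\le C\lambda$ on the members of $\mathcal U(D)$ and on their first $J$ generations of descendants. Applying Lemma \ref{le:desc}(i) to the $J$-th generation, when it exists, gives the first inequality.

For the second, let $x\notin D^\circ$ lie in the square concentric with $D$ of half its side. Then $x$ belongs to some $Q_1\in\mathcal U(D)$. As long as $B(x_{Q_i},5r_{Q_i})$ meets a strictly larger member of $\mathcal U(D)$, call one such member $Q_{i+1}$. Let $Q$ be the last square. The sides grow by a factor at least $A\ge100$, so $|x-x_Q|\le2r_Q$. Also $r_Q\le r_D/A$, and hence
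\[
B(x_Q,5r_Q)\subset B(x,7r_Q)\subset D.
\]
Every member of $\mathcal L(D)$ meeting $B(x_Q,5r_Q)$ has side at most $A^{-J}r_Q$, so $E_Q\subset D^\circ$. Thus the Hardy--Littlewood maximal function of the indicator of $D^\circ$ is at least $c$ at $x$. The weak $(1,1)$ inequality gives $|D|/4\le C|D^\circ|$.\qed

\section{Nodal sets on surfaces}\label{sec:surf}

\begin{thm}\label{th:surf}
Let $(M,g)$ be a smooth closed connected surface, let $V$ be real and Lipschitz, and let $u$ be a nonzero real solution of \eqref{eq:sch} with $h$ small. Then \eqref{eq:lp} holds, and in particular $\HH^1(Z_u)\le Ch^{-1}$. The constants depend only on $(M,g)$, $p$ and a bound for $\|V-E\|_{W^{1,\infty}}$. If $E\ge\min V+\delta$ with $\delta>0$, then also $\HH^1(Z_u\cap\{V<E\})\ge c_\delta h^{-1}$ for $h<h_\delta$.
\end{thm}

\begin{rem}
It follows that every weak limit of the measures $h\HH^1|_{Z_u}$ has a density in $L^p$ for all $p<2$. The case $p=2$ of \eqref{eq:lp} fails even on the round sphere with $V=0$. Indeed, $\Re(X_1+iX_2)^l$ vanishes on $2l$ equally spaced meridians. At distance $t\in(h,c)$ from a pole, $h^{-1}\HH^1(Z_u\cap B(x,h))$ is then comparable to $1/t$.
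\end{rem}

\subsection{Upper bounds}

The next lemma is a version of \cite[Theorem 2.1.1]{RF}. We prove it with the integration by parts of \cite{Do}.

\begin{lem}\label{le:len}
There are absolute constants $\eps_0,C>0$ with the following property. Let $U\ne0$ be a real solution of $\Delta U+qU=0$ in $B_4$, with $q$ real and Lipschitz and $|q|\le\eps_0$. Then
\[
\HH^1(Z_U\cap B_1)\le C(1+N),\qquad N=\log\big(\|U\|_{B_4}/\|U\|_{B_1}\big).
\]
\end{lem}

\begin{proof}
Assume that $U$ has a zero in $B_1$. For small $\eps_0$, the solution $\psi$ of the same equation with boundary value $1$ has $\|\psi-1\|_{C^1}\le\frac12$. The quotient $v=U/\psi$ solves $\dv(\psi^2\nabla v)=0$, so $w=\partial_1v-i\partial_2v$ satisfies $|\bar\partial w|\le C|w|$. Let $\gamma$ be the Cauchy transform of the bounded function $\bar\partial w/w$, taken to be zero where $w=0$. Then $w=e^\gamma f$ with $f$ holomorphic and $\|\gamma\|_\infty+\|\nabla\gamma\|_{B_4}\le C$.

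We have $\|U\|_{B_1}\le C\max_{\overline B_1}|f|$ because $v$ has a zero in $B_1$, and $\sup_{B_{7/2}}|f|\le C\|U\|_{B_4}$ by elliptic estimates. Applying \eqref{eq:riesz} to $(C+N)^{-1}\log(|f|/\sup_{B_{7/2}}|f|)$ gives $\int_{B_2}|f'/f|\le C(1+N)$.

Off the discrete zeros of $f$, the unit field $e=\nabla v/|\nabla v|$ satisfies $|\nabla e|\le|\nabla\gamma|+|f'/f|$. So $e\in W^{1,1}(B_2)$. For $0\le\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$,
\[
\int\chi\,|\nabla\tanh(v/\eps)|=-\int\tanh(v/\eps)\,\dv(\chi e)\le C(1+N).
\]
Away from the zeros of $f$ the set $Z_U$ is a regular curve. So the lower limit of the left side as $\eps\to0$ is at least $2\HH^1(Z_U\cap B_1)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lp}]
We may assume $p>1$. Take finitely many isothermal charts, defined near $\overline B_4$, such that the squares $\frac12Q_0$ cover $M$. In each chart $\Delta u+qu=0$ with $|q|,|\nabla q|\le Ch^{-2}$.

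We first show that $\|u\|_{B_1}\ge e^{-C/h}\|u\|_M$ in each chart; compare \cite[Theorem 3.1]{J}. Otherwise there are solutions $u_j$, with $\|u_j\|_M$ a fixed small constant, such that $\|u_j\|_{B_1}\le e^{-S_j}$ in one chart, where $S_j=j/h_j$. Apply Lemma \ref{le:lim} with $b_j=0$ in all charts. By \eqref{eq:lim} the limits agree on overlaps and their maximum over $M$ is $0$. The maximum principle gives $F\equiv0$, which contradicts \eqref{eq:lim} for $O=B_1$.

We can therefore take $\lambda=C/h$ so large that $N(Q_0)\le\lambda$ and $|q|,|\nabla q|\le\eps_0A^{-2}\lambda^2$. Choose $r=A^{-K}\in[1/\lambda,A/\lambda)$. By Lemma \ref{le:len}, each square of generation $K$ satisfies
\[
\HH^1(Z_u\cap Q)\le Cr(1+rN(Q)).
\]
A ball of radius $h$ centered in $\frac12Q_0$ is covered by boundedly many of these squares. So the integral in \eqref{eq:lp} over $\frac12Q_0$ is at most $C\sum_Q|Q|(1+rN(Q))^p$, which is bounded by Theorem \ref{th:dp}. For $p=1$, Fubini's theorem shows that the integral over $M$ is comparable to $h\HH^1(Z_u)$.
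\end{proof}

\subsection{Lower bounds in the allowed region}

This is the classical argument; compare \cite{Br,J}. On a coordinate disc of fixed size we have $q\ge c_\delta h^{-2}$. Every disc of radius $C_\delta h$ inside it contains a zero of $u$, since a positive solution would force its first Dirichlet eigenvalue to be at least $c_\delta h^{-2}$. By the maximum principle for the quotient $v$ of Lemma \ref{le:len}, every circle of radius at most $ch$ about a zero meets $Z_u$. So the disc of radius $ch$ about a zero contains nodal length at least $ch$. There are at least $c_\delta' h^{-2}$ disjoint such discs, which completes the proof of Theorem \ref{th:surf}.\qed

\section{Self-similar weights}\label{sec:wt}

From now on $n\ge3$. A smooth function $\psi$ is \emph{admissible} at $x\in\R^n$ if $\nabla\psi(x)\ne0$ and the trace $\tr_\Pi\psi''(x)$ is positive on some $2$-plane $\Pi$ containing $\nabla\psi(x)$. This is an open condition on the $2$-jet. It is invariant under similarities and under $\psi\mapsto a\psi+c$ with $a>0$.

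Put $\psi_0(x)=2|x|^{1/2}$, and call the functions $a\psi_0(\cdot-y)+c$ with $a>0$ \emph{models}. At a given point a model can have any value, any nonzero gradient, and any Hessian of the form
\begin{equation}\label{eq:model}
\kappa\big(I-\tfrac32\,\nu\otimes\nu\big),\qquad\kappa>0,
\end{equation}
where $\nu$ is the direction of the gradient. Models are admissible away from their centers.

Let $Q_\rho=e_1+[-\rho,\rho]^n$. A \emph{cell} of $\psi$, with \emph{ratio} $r$ and \emph{slope} $L$, is a cube $S(Q_\rho)$, where $S$ is a similarity of ratio $r$ and $\psi\circ S=Lr\psi_0+c$ near $Q_\rho$. Thus $L$ is the value of $|\nabla\psi|$ at the center of the cell.

\begin{prop}\label{pr:cell}
There are $0<\rho<1/(16n)$ and an admissible function $\psi_1$ on $\R^n\setminus0$ with the following properties. The difference $\psi_1-\psi_0$ is supported in the interior of $Q_\rho$ and is bounded by $\frac18$. In that interior $\psi_1$ has finitely many disjoint cells $S_i(Q_\rho)$, and
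\[
L_i\ge1,\qquad L_ir_i\le\tfrac12,\qquad\Gamma:=\sum_iL_ir_i^n>1 .
\]
\end{prop}

\subsection{Gluing}

\begin{lem}\label{le:glue}
Let $\psi,\tilde\psi$ be admissible on an open set in which $\Sigma=\{\psi=\tilde\psi\}$ is compact. Assume that on $\Sigma$ the two gradients are different and the segment joining them avoids $0$. Then $\max(\psi,\tilde\psi)$ can be made smooth and admissible by an arbitrarily small change in an arbitrarily small neighborhood of $\Sigma$. The new gradient is a convex combination of $\nabla\psi$ and $\nabla\tilde\psi$.
\end{lem}

\begin{proof}
Take a smooth convex $\vartheta$ with $\vartheta(t)=\max(t,0)$ for $|t|\ge1$ and $\vartheta''>0$ on $(-1,1)$. Put $d=\tilde\psi-\psi$ and use $\psi+\eps\vartheta(d/\eps)$ near $\Sigma$. Its gradient is $\nabla\psi+\vartheta'\nabla d\neq0$ and its Hessian is
\[
\psi''+\vartheta'd''+\eps^{-1}\vartheta''\,\nabla d\otimes\nabla d .
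\]
The last term is nonnegative. By openness there is $\delta>0$, independent of $\eps$, such that the function is admissible wherever $\vartheta'\notin[\delta,1-\delta]$. Elsewhere $\vartheta''\ge c_\delta$, and for small $\eps$ any plane containing $\nabla d$ and the gradient works.
\end{proof}

\subsection{Proof of Proposition \ref{pr:cell}}

Radial wells and a preparatory oscillation were used in \cite{O2}. The point here is to return exactly to a model on almost all of each well.

Suppose that $\psi$ depends only on the coordinate along an axis and on the distance $t>0$ to it. Let $\nu=\nabla\psi/|\nabla\psi|$. Let $\tau$ be a unit vector orthogonal to the axis and to $\nabla t$, which exists since $n\ge3$. Then
\[
\psi''(\nu,\tau)=0,\qquad\psi''(\tau,\tau)=t^{-1}\partial_t\psi,\qquad\psi''(\nu,\nu)=\partial_\nu|\nabla\psi| .
\]
So on $\Pi=\operatorname{span}(\nu,\tau)$ we have
\begin{equation}\label{eq:axis}
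\tr_\Pi\psi''=t^{-1}\partial_\nu(t|\nabla\psi|).
\end{equation}

\emph{Step 1: a flat well.} Let $f(t)=-c\exp(-1/(1-t^2))$ for $|t|<1$ and $f=0$ otherwise, and let $W=(1+f'^2)^{1/2}$. Fix $c>0$ so small that $tW'\ge-W/4$. Consider
\[
\Psi(x)=x_1+f(|x'|)\quad\text{on}\quad Y=\{0<x_1<1,\ 0<|x'|<1\}.
\]
On $Y$ we have $|\nabla\Psi|=W>1$, $\Psi''(\tau,\tau)=f'/t>0$ and $\Psi''(\nu,\nu)=f'W'/W\ge-f'/(4t)$. With $\kappa=3f'/(4t)$, therefore,
\begin{equation}\label{eq:above}
\Psi''>\kappa\big(I-\tfrac32\,\nu\otimes\nu\big)\quad\text{as forms on }\Pi .
\end{equation}
In particular $\Psi$ is admissible on $Y$.

\emph{Step 2: filling the well with cells.} Let $\eps>0$. We construct an admissible $\tilde\Psi$ on $Y$, equal to $\Psi$ off a compact subset and $\eps$-close to it in $C^1$. For all small $\rho$ it will have finitely many disjoint cells filling $Y$ up to measure $\eps$.

At $x_0\in Y$ take orthonormal coordinates $y$ in which $\Pi$ is the $(y_1,y_2)$-plane. For large $K$, adding $K\sum_{i\ge3}dy_i^2$ to $\Psi''(x_0)$ makes \eqref{eq:above} true on all of $\R^n$. Let $G$ be smooth and periodic, with $G''=K$ except on a small fraction of the period. Take a small ball about $x_0$ and a cutoff $0\le\chi\le1$ supported in it and equal to $1$ on nearly all of it. The function
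\[
\Psi+\delta^2\chi\sum_{i\ge3}G(y_i/\delta)
\]
has gradient $\nabla\Psi+O(\delta)$ and Hessian $\Psi''+\chi\sum_{i\ge3}G''(y_i/\delta)\,dy_i^2+O(\delta)$. The middle term vanishes on $\Pi$ and is bounded independently of the ball and of $\delta$. So the function is admissible if first the ball and then $\delta$ are small. On nearly all of the ball its Hessian strictly exceeds a form \eqref{eq:model} on $\R^n$.

By Vitali's covering theorem we can do this in finitely many disjoint balls that nearly fill $Y$. We get an admissible $\Psi_1$ whose Hessian strictly exceeds a form \eqref{eq:model} at each point of a compact set $Y_1$ of nearly full measure.

For $x\in Y_1$, let $\psi_x$ be the model with that Hessian and with the value and gradient of $\Psi_1$ at $x$. Then $\Psi_1-\psi_x$ has a nondegenerate local minimum at $x$, and by compactness we can make this uniform in $x$. Its local sublevel sets $\{\Psi_1-\psi_x\le\eta\}$ shrink to $x$ with bounded eccentricity as $\eta\to0$. By Vitali's theorem again, finitely many small disjoint ones cover nearly all of $Y_1$. Near each, replace $\Psi_1$ by $\max(\Psi_1,\psi_x+\eta)$ and apply Lemma \ref{le:glue}. The result $\tilde\Psi$ equals a model on each of finitely many disjoint open sets that nearly fill $Y$.

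Divide nearly all of these sets into small pieces on which the distance and direction to the center of the model are almost constant. Cells centered in one piece can be taken almost parallel and of almost equal size. For small $\rho$, the cells centered on a cubical lattice of slightly larger spacing are disjoint and nearly fill the piece. This completes the construction.

Choose $\Gamma_0>1$ with $\int_{Y\cap\{W>\Gamma_0\}}W>\Gamma_0|Y|$. Take $\eps$ small and discard the cells of slope less than $\Gamma_0$. For all small $\rho$ the remaining cells $E_i$ satisfy
\begin{equation}\label{eq:gain}
L_i\ge\Gamma_0,\qquad\sum_iL_i|E_i|\ge\Gamma_0|Y| .
\end{equation}
Fix such a $\rho$ with $\Gamma_1:=\Gamma_0\min_{Q_\rho}|x|^{-1/2}>1$. Fix also a smaller concentric cube $Q'$ with $\Gamma_1|Q'|>|Q_\rho|$.

\emph{Step 3: wells in the model.} On $S^{n-1}$ take finitely many disjoint closed caps of radii $\delta_i\le\delta$, covering all but measure $\delta$. Let $\vartheta_i(x)$ be the angle between $x$ and the center of the $i$-th cap, and put
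\[
w=\log|x|+\sum_i\delta_if(\vartheta_i/\delta_i),\qquad\psi^\delta=2e^{w/2}.
\]
In the cone over the $i$-th cap, $t|\nabla w|=W(\vartheta_i/\delta_i)\sin\vartheta_i$. For small $\delta$ this increases with $\vartheta_i$, and $\partial_\nu\vartheta_i\ge0$. By \eqref{eq:axis}, $w''$ has nonnegative trace on a plane containing $\nabla w$. This remains true on the axes by continuity, and outside the cones, where $w=\log|x|$. Since $(\psi^\delta)''=e^{w/2}(w''+\frac12\nabla w\otimes\nabla w)$, the function $\psi^\delta$ is admissible.

Let $0\le\chi\le1$ be supported in the interior of $Q_\rho$ and equal to $1$ near $Q'$. Fix $0<\eta<1/40$ so that $\psi_0-3\eta\chi$ is admissible and has positive radial derivative. For small $\delta$ we have $\psi_0-\eta<\psi^\delta\le\psi_0$ on $Q_\rho$. By Sard's theorem, Lemma \ref{le:glue} applies to $\psi_0-3\eta\chi$ and $\psi^\delta-\eta'$ for some $\eta'\in(\eta,2\eta)$; both have positive radial derivative. The glued function equals $\psi_0$ near $\partial Q_\rho$ and $\psi^\delta-\eta'$ near $Q'$.

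Each cone contains a stack of disjoint coaxial cylinders $S(Y)$. Here $S(0)$ lies on the axis at distance $R$ from $0$, the ratio of $S$ is $R\delta_i$, and successive values of $R$ differ by the factor $1+\delta_i$. As $\delta\to0$, the cylinders contained in $Q'$ fill it up to measure $o(1)$. Uniformly over these cylinders,
\[
\frac{\psi^\delta\circ S-2R^{1/2}}{R^{1/2}\delta_i}\longrightarrow\Psi\quad\text{in }C^2_{\rm loc}(Y).
\]
Use a fixed cutoff in $C_c^\infty(Y)$ to make the left side equal to $\Psi$ near $\supp(\tilde\Psi-\Psi)$ and near the cells $E_i$. For small $\delta$ this keeps it admissible. Then replace $\Psi$ by $\tilde\Psi$ there. Doing so in every cylinder contained in $Q'$ defines $\psi_1$.

The slopes in \eqref{eq:gain} get multiplied by $R^{-1/2}$. So the cells of $\psi_1$ have $L_i\ge\Gamma_1$, $L_ir_i=O(\delta)$ and $\sum L_ir_i^n\ge\Gamma_1|Q'|/|Q_\rho|-o(1)$. A small $\delta$ gives the proposition.\qed

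\subsection{Iteration}

Write $\psi_1\circ S_i=L_ir_i\psi_0+c_i$. Define $\psi_{k+1}$ to be $\psi_1$ off the cells, and set $\psi_{k+1}\circ S_i=L_ir_i\psi_k+c_i$ on $Q_\rho$. By induction $\psi_k$ is smooth on $\R^n\setminus0$, equals $\psi_0$ outside $Q_\rho$, and satisfies $|\psi_k-\psi_0|\le\frac14$ and $\int_{Q_\rho}|\nabla\psi_k|\ge c\Gamma^k$.

Let $r_*=\min r_i$. Given a large $R$, let $k$ be the largest integer with $r_*^{-k}\le R$. Then
\begin{equation}\label{eq:mass}
\int_{Q_\rho}|\nabla\psi_k|\ge cR^{\kappa_0},\qquad\kappa_0=\frac{\log\Gamma}{\log(1/r_*)}>0 .
\end{equation}
Near each $y\in Q_\rho$ we have $\psi_k=Lr\,\psi_1\circ S^{-1}+c$, where $S$ has ratio $r\in[1/R,1]$, $S^{-1}y\in Q_\rho$ and $1\le L\le1/r$. By compactness of $Q_\rho$, at $y$ and for some plane $\Pi\ni\nabla\psi_k(y)$,
\begin{equation}\label{eq:unif}
|\nabla\psi_k|\ge c,\qquad c\,\frac{|\nabla\psi_k|}r\le\tr_\Pi\psi_k'',\qquad|\psi_k''|\le C\frac{|\nabla\psi_k|}r,\qquad|\partial^\alpha\psi_k|\le C_\alpha R^{|\alpha|}.
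\end{equation}
The constants do not depend on $R$, and $\kappa_0$ depends only on $n$.

\section{Nodal sets for Gevrey potentials and metrics}\label{sec:gev}

A function belongs to $G^s$ if locally $|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!^s$. We write $G_c^s$ for those of compact support, and $g_0$ for the round metric on $S^n\subset\R^{n+1}$.

\begin{thm}\label{th:gev}
For each $n\ge3$ there is $c_n>0$ such that the following holds for every $s>1$.

(a) There are a real $V\in G^s(S^n)$, numbers $h_j\to0$ and nonzero real solutions of $(-h_j^2\Delta_{g_0}+V-1)u_j=0$ satisfying \eqref{eq:power}.

(b) There are a $G^s$ metric $g$ on $S^n$, numbers $h_j\to0$ and nonzero real solutions of $(-h_j^2\Delta_g-1)u_j=0$ satisfying \eqref{eq:power}.

\noindent Both $V$ and $g-g_0$ can be taken arbitrarily small in $C^\infty$.
\end{thm}

\subsection{The operators and the weight}

Let $z=X_1+iX_2$ on $S^n$, and let $T=\{|z|\le\frac12\}$. Use stereographic coordinates $x\in\R^n$ from the point $z=1$, translated so that $z=0$ at $x=0$. Then $T$ is compact in the chart and $g_0=\Lambda(x)^2dx^2$ with $\Lambda$ analytic.

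We treat the two cases together. Let $\beta$ be small and supported in $T$, real valued in case (a) and a real symmetric matrix in case (b). Put $\lambda=1/h$ and $P_\beta=\dv(a\nabla\,\cdot\,)+\lambda^2q$, where
\begin{align*}
\text{(a)}\quad&a=\Lambda^{n-2}I,&q&=\Lambda^n(1-\beta),\\
\text{(b)}\quad&a=\Lambda^{n-2}(I+\beta),&q&=\Lambda^n\det(I+\beta)^{1/(n-2)}.
\end{align*}
Then $P_\beta u=0$ is the equation of the theorem, with $V=\beta$ in case (a) and $g=qa^{-1}$ in case (b). We regard it as a self-adjoint eigenvalue problem on $S^n$ with eigenvalue $\lambda^2$.

Let $\dot P_\eta=\partial_tP_{\beta+t\eta}|_{t=0}$. For compactly supported $\eta$ we have $\int w\dot P_\eta u=\int\eta\cdot\mathcal T(u,w)$. In the two cases, with $\odot$ the symmetrized tensor product,
\[
\mathcal T=-\lambda^2\Lambda^nuw,\qquad\mathcal T=-\Lambda^{n-2}\nabla u\odot\nabla w+\frac{\lambda^2q}{n-2}\,uw\,(I+\beta)^{-1}.
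\]
Evaluating the second form on a unit vector orthogonal to $\nabla u$, we see that in both cases
\begin{equation}\label{eq:T}
|\mathcal T(u,w)|\ge c\lambda^2|uw| .
\end{equation}

We let $\lambda=(l(l+n-1))^{1/2}$ with $l$ a large integer, and set
\[
\eps=\frac{1-1/s}{20},\qquad\sigma=1+\frac\eps2<s,\qquad\theta=1-10\eps>\frac1s,\qquad R=\lambda^\eps,\qquad\mu=\lambda R .
\]
With $k$ chosen from $R$ as above, and constants $A>1$, $0<d<1$ and $t$, put
\begin{gather*}
\phi_0=\log|z|,\qquad\phi_1=Ad^{1/2}\psi_k(x/d)-t,\qquad\phi_2=A\psi_0(x-de_1)-t,\\
\phi=\max(\phi_0,\phi_1,\phi_2).
\end{gather*}
Off the cube $dQ_\rho$ we have $\phi_1=A\psi_0-t$.

Let $y\in T$ and let $\phi_i$ be the larger of $\phi_1,\phi_2$ at $y$. Since $|\psi_k-\psi_0|\le\frac14$, the point $y$ is at distance at least $d/4$ from the singularity of $\phi_i$. Put $p=\nabla\phi_i(y)$, $L=|p|$ and $H=\phi_i''(y)$. By \eqref{eq:unif} and the homogeneity of $\psi_0$, there are $r\in[d/(4R),C_*]$ and a plane $\Pi\ni p$ with
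\begin{equation}\label{eq:jet}
L\ge A/C_*,\qquad|H|\le C_*L/r,\qquad\tr_\Pi H\ge L/(C_*r).
\end{equation}
Here $C_*$ is independent of $A$, $d$ and $R$.

We now fix the constants in order. First take $A$ large and $\eps_0>0$ small in terms of $C_*$, as required in Lemma \ref{le:beam}. Next, with $\Theta=A\max(\psi_0(x),\psi_0(x-de_1))$, take $t_0$ such that $\Theta-t_0<\log\frac14$ on $T$ for all $d<1$. Finally take $d$ so small that $B_{2d}\subset T$ and $\phi_0<-t_0-1$ on $B_{2d}$. For $t\in(t_0,t_0+1)$ we then have $\phi=\phi_1$ on a fixed neighborhood of $dQ_\rho$. Define
\[
K_t=\{x\in T:\phi_0\le\Theta-t\},\qquad\OO=\{x\in T:\phi_0<\Theta-t_0\}.
\]
The compact sets $K_t$ exhaust the open set $\OO$ as $t\downarrow t_0$. On $K_t$ we have $\phi=\max(\phi_1,\phi_2)$, and on $T\setminus K_t$ we have $\phi=\phi_0$.

Until the end of Section \ref{ss:sign}, fix $\beta\in G_c^\sigma(\OO)$ with $\|\beta\|_{C^1}<\eps_0$, and write $P=P_\beta$. Constants may depend on $\beta$ and $s$, but not on $\lambda$. Choose $0<\delta<\frac13$ with $\supp\beta\subset K_{t_0+3\delta}$, and set $t=t_0+2\delta$ and $K=K_{t_0+\delta}$. Near $T$ the function $\phi$ is bounded and $CR$-Lipschitz. Mollifying $\lambda\phi$ at scale $1/\mu$ and exponentiating gives a smooth $m$ comparable to $e^{\lambda\phi}$, with $|\partial^\alpha m|\le C_\alpha\mu^{|\alpha|}m$.

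\subsection{Quasimodes}

The next lemma is a uniform version of the complex WKB construction of H\"ormander \cite[Chapter VI]{H2}; see \cite{DSZ} for its analytic form.

\begin{lem}\label{le:beam}
For large $\lambda$ and each $y\in K_t$ there is $w_y\in C_c^\infty(B(y,R^{-4});\mathbb C)$ with
\[
|\partial^\alpha w_y|\le C_\alpha\mu^{|\alpha|}m,\qquad|w_y|\ge cm\ \text{ on }B(y,1/\mu),\qquad|Pw_y|\le e^{-c\lambda R^{-8}}m .
\]
\end{lem}

\begin{proof}
Use the notation of \eqref{eq:jet}, and let $\mathsf p(x,\zeta)=\Lambda^{2-n}(a\zeta\cdot\zeta+q)$. Its matrix $\tilde a=\Lambda^{2-n}a$ is $I+O(\eps_0)$ in $C^1$. So we can solve $\mathsf p(y,\zeta)=0$ with $\zeta=p+i\xi$, where $\xi/L$ is within $O(\eps_0+A^{-2})$ of a unit vector of $\Pi\cap p^\perp$. Put $Z=\tilde a(y)\zeta$ and $Y=HZ+\frac12\partial_x\mathsf p(y,\zeta)$. Then $|Y|\le CL^2/r$ and
\[
2\gamma:=\Re(Y\cdot\overline Z)=L^2\tr_\Pi H+O\big((\eps_0+A^{-2})L^3/r\big)\ge cL^3/r .
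\]
This is the condition that fixes $A$ and $\eps_0$.

Complete $Z_1=\Re Z$ and $Z_2=\Im Z$ to an almost orthogonal basis $Z_j$ of vectors of length about $L$, and let $Y_j=Y\cdot Z_j$. In this basis define the symmetric bilinear form $N=\gamma I+iN'$ by
\[
N'_{1j}=\Im Y_j-\gamma\delta_{2j},\qquad N'_{2j}=\gamma\delta_{1j}-\Re Y_j,\qquad N'_{ij}=0\quad(i,j\ge3).
\]
The definition of $\gamma$ says exactly that $N'_{12}=N'_{21}$. As a matrix in the standard basis, $N$ satisfies $NZ=Y$, $|N|\le CL/r$ and $\Re N\ge cL/r$. Thus $(H-N)Z+\frac12\partial_x\mathsf p=0$. In other words, the gradient $\zeta$ and the Hessian $H-N$ solve the eikonal equation to first order at $y$.

Rescale by $x=y+X/R$ and put $\tau=\lambda L/R$. Replace $a,q$ by their Taylor polynomials $\hat a,\hat q$ at $y$ of degree $\lfloor\lambda\rfloor$. For $j\le\lambda+2$, the term of degree $j$ is at most $C(C\lambda^{\sigma-1}/R)^j=C(C\lambda^{-\eps/2})^j$ on the complex ball $|X|\le1$. So the polynomials are uniformly bounded there. By the same derivative bounds, the remainders are $O(e^{-\lambda})$ in $C^1$ on the real ball.

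The hyperplane $p^\perp$ is uniformly noncharacteristic, since $|Z\cdot p|\ge cL^2$. The Cauchy--Kovalevskaya theorem with quadratic data on it gives a holomorphic $\Phi$, uniformly bounded on a fixed complex ball, with
\[
\hat a\nabla\Phi\cdot\nabla\Phi+L^{-2}\hat q=0,\qquad\Phi(0)=0,\quad\nabla\Phi(0)=\frac\zeta L,\quad\Phi''(0)=\frac{H-N}{LR}.
\]
The transport equations for $e^{\tau\Phi}\sum\tau^{-j}b_j$ are
\[
2\hat a\nabla\Phi\cdot\nabla b_j+\dv(\hat a\nabla\Phi)b_j=-\dv(\hat a\nabla b_{j-1}),\qquad b_{-1}=0 .
\]
Straighten the vector field by holomorphic coordinates $(v_1,v')$ centered at $0$, and take $b_0=1$ on $v_1=0$. The quotients $f_j=b_j/b_0$ satisfy $\partial_1f_j=\mathcal Ef_{j-1}$, where $\mathcal E$ has order two and uniformly bounded holomorphic coefficients. For $j\ge1$ we take $f_j=0$ on $v_1=0$.

Let $\mathsf d=c-|v_1|-|v'|$. If $|f|\le\mathsf d^{-j}$ on $\{\mathsf d>0\}$, the Cauchy estimates give $|\mathcal Ef|\le C(j+1)^2\mathsf d^{-j-2}$. Its primitive in $v_1$ is then at most $C(j+1)\mathsf d^{-j-1}$. Hence $|f_j|\le C^jj!$ on a fixed smaller ball. The sum $b=\sum_{j\le c\tau}\tau^{-j}b_j$ equals $b_0(1+O(1/\tau))$ and leaves an error $O(e^{-c\tau})|e^{\tau\Phi}|$.

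The function $\tilde\phi(X)=RL^{-1}(\phi_i(x)-\phi_i(y))$ has third derivatives $O(R)$. So for real $|X|\le R^{-3}$,
\[
\Re\Phi-\tilde\phi\le-cR^{-1}|X|^2+CR|X|^3\le-c'R^{-1}|X|^2 .
\]
Take $w_y=\chi(R^3X)e^{\lambda\phi(y)+\tau\Phi}b$, where $\chi\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. The exponential factor is at most $e^{\lambda\phi_i}\le Cm$. On the support of $\nabla\chi$ it is smaller by a factor $e^{-c\tau R^{-7}}$, and $\tau\ge c\lambda/R$. Each $x$-derivative costs at most $CR(\tau+R^3)\le C\mu$. On $B(y,1/\mu)$ both $\tau\Phi$ and $\lambda\phi$ vary by $O(1)$. The three estimates follow.
\end{proof}

\begin{lem}\label{le:quasi}
For large $\lambda$ there is a real $u\in C^\infty(S^n)$, equal to $\Re z^l$ outside $K$, such that $\supp Pu\subset K$ and, on $T$,
\begin{equation}\label{eq:quasi}
|\partial^\alpha u|\le C_\alpha\mu^{n+|\alpha|}m,\qquad|Pu|\le e^{-\mu^\theta}m,\qquad\int_T|u/m|^{-1/2}\le C\mu^n .
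\end{equation}
\end{lem}

\begin{proof}
Cover $K_t$ by $O(\mu^n)$ balls $B(y,1/\mu)$ with $y\in K_t$. Let $u=u_0+\Re\sum\gamma_yw_y$, where $u_0=\Re z^l$ and the $\gamma_y$ are independent and uniform in the unit disc. The spherical harmonic $u_0$ satisfies $|\partial^\alpha u_0|\le C_\alpha\lambda^{|\alpha|}m$. Also $Pu_0$ is supported in $\supp\beta$, where $\phi_0\le\phi-\delta$. Since $\mu^\theta\le\lambda^{1-9\eps}$, the first two estimates hold for all choices of $\gamma_y$.

Conditioning on the other coefficients gives $\mathbb E|u(x)|^{-1/2}\le C|w_y(x)|^{-1/2}$ for each $y$. So $\mathbb E|u/m|^{-1/2}\le C$ on $K_t$. At $x\in T\setminus K_t$, either $\sum|w_y|\le|u_0|/2$ or some $|w_y|\ge c\mu^{-n}|u_0|$. In both cases
\[
\mathbb E|u/m|^{-1/2}\le C\mu^{n/2}|u_0/m|^{-1/2}\le C\mu^{n/2}|\cos(l\arg z)|^{-1/2}.
\]
The integral of the last factor over $T$ is bounded independently of $l$. So some choice of the $\gamma_y$ gives the third estimate.
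\end{proof}

\subsection{Gevrey correction}

Put $\|\eta\|_{G^s}=\sup_\alpha|\alpha|!^{-s}\|\partial^\alpha\eta\|_\infty$. This norm is finite on $G_c^\sigma$.

\begin{prop}\label{pr:corr}
For large $\lambda$ there are real $\eta,v\in C_c^\infty(\OO)$ with $P_{\beta+\eta}(u+v)=0$. Moreover $\|\eta\|_{G^s}\to0$ as $\lambda\to\infty$, and $|v|\le C_M\mu^{-M}m$ for every $M$.
\end{prop}

\begin{proof}
Fix $\gamma>0$ and an integer $J$ with
\begin{equation}\label{eq:par}
1+\gamma<s\theta,\qquad J\ge\theta(J+1),\qquad J>1/(s-\sigma).
\end{equation}
By the Weierstrass theorem there is a polynomial $\varrho$ with $\varrho\le1$ on $T$, $\varrho>0$ on $K$ and $\varrho<0$ on $T\setminus\OO$. On $\Omega=T\cap\{\varrho>0\}\Subset\OO$, and for $j\ge0$, define
\begin{gather*}
\omega=\exp(-\varrho^{-J}),\qquad\nu=\mu+\varrho^{-J-1},\qquad\nu_j=\mu+2^{j(J+1)},\\
\Omega_j=\{\tfrac12\le2^j\varrho\le1\},\qquad\Omega_j^*=\{\tfrac18<2^j\varrho<4\},\qquad\chi_j=\chi(2^j\varrho).
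\end{gather*}
Here $\chi\in G_c^\sigma((\frac14,2))$ equals $1$ on $[\frac12,1]$, and $\chi_j$ is extended by zero outside $\Omega$. Let $\Pi_j$ be the Fourier projection on $|\xi|\le\nu_j^{1+\gamma}$. Below, $N$ denotes an exponent independent of $\lambda$ and $j$, which may increase from line to line.

Put $U=u/m$ and
\[
\mathcal Lw=(m\omega)^{-1}P(m\omega w),\qquad\mathcal D\eta=(m\omega)^{-1}\dot P_{\omega\eta}u .
\]
The formal adjoint $\mathcal D^*w=\omega\mathcal T(u,w/(m\omega))$ has order at most one, and $|\mathcal D^*w|\ge c|Uw|$ by \eqref{eq:T}. On $\Omega_j^*$, in the variable $\nu_jx$, the operator $\nu_j^{-2}\mathcal L^*$ is uniformly elliptic. In that variable, its coefficients and those of $\nu_j^{-n-2}\mathcal D^*$ have uniformly bounded derivatives of each order.

\emph{Step 1: an a priori estimate.} We show that for $w\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:obs}
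\|w\|^2\le\|\nu^N\mathcal L^*w\|^2+\sum_j\nu_j^{2N}\|\Pi_j\chi_j\mathcal D^*w\|^2 .
\end{equation}
Write $I_j=\|w\|_{\Omega_j^*}+\|\mathcal L^*w\|_{\Omega_j^*}$. Since $2^j/\nu_j\le\mu^{-1/2}$, the balls of radius $1/\nu_j$ centered in $\supp\chi_j$ lie in $\Omega_j^*$. Interior estimates give $\|\nabla(\chi_jw)\|\le C\nu_jI_j$.

By \eqref{eq:quasi}, the set $E=\{|U|<\nu_j^{-8n}\}$ has measure at most $C\nu_j^{-3n}$. The H\"older and Sobolev inequalities give $\|\chi_jw\|_E\le C|E|^{1/n}\|\nabla(\chi_jw)\|$. Off $E$ we use $|\mathcal D^*w|\ge c|Uw|$. Therefore
\begin{equation}\label{eq:small}
\|w\|_{\Omega_j}\le C\nu_j^{8n}\|\chi_j\mathcal D^*w\|+C\nu_j^{-2}I_j .
\end{equation}

Next cover $\supp\chi_j$ by balls of radius $c/\nu_j$ whose doubles have bounded overlap. On each double write $w=w'+w''$, where $\mathcal L^*w''=0$ and $w'$ has zero boundary values. For small $c$ this is possible, and in the rescaled variable $w'$ is controlled in $H^1$ by $\mathcal L^*w$. On the smaller ball, $w''$ is controlled in every rescaled Sobolev norm by $w$ and $\mathcal L^*w$. A partition of unity gives $\chi_j\mathcal D^*w=F'+F''$ with
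\[
\|F'\|\le C\nu_j^{n+2}\|\mathcal L^*w\|_{\Omega_j^*},\qquad\|\nabla^MF''\|\le C_M\nu_j^{n+2+M}I_j .
\]
Hence
\[
\|(1-\Pi_j)\chi_j\mathcal D^*w\|\le C\nu_j^{n+2}\|\mathcal L^*w\|_{\Omega_j^*}+C_M\nu_j^{n+2-\gamma M}I_j .
\]
Insert this in \eqref{eq:small} with $\gamma M\ge9n+4$, square, and sum over $j$. The sets $\Omega_j^*$ have bounded overlap, so the terms $C\nu_j^{-4}\|w\|^2_{\Omega_j^*}$ are absorbed for large $\lambda$. This proves \eqref{eq:obs}.

\emph{Step 2: the linearized equation.} Let $F\in L^2(\Omega)$ be real. By \eqref{eq:obs}, $\langle F,w\rangle$ is a bounded linear functional of the vector $(\nu^N\mathcal L^*w,(\nu_j^N\Pi_j\chi_j\mathcal D^*w)_j)$. The Riesz theorem gives real $\tilde v$ and $\eta_j=\Pi_j\eta_j$, depending linearly on $F$, with
\[
\mathcal L\tilde v+\mathcal D\sum_j\chi_j\eta_j=F\ \text{ in }\Omega,\qquad\|\nu^{-N}\tilde v\|\le\|F\|,\qquad\|\eta_j\|\le\nu_j^N\|F\| .
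\]
Bernstein's inequality, followed by interior estimates for $\tilde v$, gives
\begin{equation}\label{eq:bern}
\|\partial^\alpha\eta_j\|_\infty\le\nu_j^{N+(1+\gamma)|\alpha|}\|F\|\ \text{ for all }\alpha,\qquad\sum_{|\alpha|\le2}\|\nu^{-N}\partial^\alpha\tilde v\|\le\|F\| .
\end{equation}
Put $v=m\omega\tilde v$ and $\eta=\omega\sum\chi_j\eta_j$, extended by zero. Then $Pv+\dot P_\eta u=m\omega F$. Since $\omega$ vanishes faster than any power of $\varrho$, cutting off near $\partial\Omega$ shows that $v\in H^2(\R^n)$. So this equation also holds across $\partial\Omega$.

\emph{Step 3: the nonlinear equation.} We have $P_{\beta+\eta}(u+v)=Pu+m\omega(F+\mathcal Q(F))$, where
\[
m\omega\,\mathcal Q(F)=(P_{\beta+\eta}-P-\dot P_\eta)u+(P_{\beta+\eta}-P)v .
\]
Each term is at least quadratic in $(\eta,v)$, and involves at most one derivative of $\eta$ and two of $v$. One factor $\omega$ remains after division by $m\omega$, and $\omega\nu^M\le C_M\mu^M$ for every $M$. So \eqref{eq:bern} gives
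\[
\|\mathcal Q(F_1)-\mathcal Q(F_2)\|\le\mu^N(\|F_1\|+\|F_2\|)\|F_1-F_2\|\qquad\text{for }\|F_i\|\le\mu^{-N}.
\]
As $\omega\ge c$ on $K$, we have $\|Pu/(m\omega)\|\le Ce^{-\mu^\theta}$. The contraction principle solves $F=-Pu/(m\omega)-\mathcal Q(F)$ with $\|F\|\le Ce^{-\mu^\theta}$.

\emph{Step 4: Gevrey bounds.} The function $\omega$ extends holomorphically to a complex $c2^{-j}$-neighborhood of $\supp\chi_j$, with modulus at most $\exp(-c2^{jJ})$. Also $\chi_j$ is uniformly $G^\sigma$ in the variable $2^jx$. The Cauchy estimates give
\[
|\partial^\alpha(\omega\chi_j)|\le C(C2^j)^{|\alpha|}|\alpha|!^\sigma\exp(-c2^{jJ}).
\]
Use Leibniz's rule, \eqref{eq:bern}, and the bound $\sum_ix^i/i!^b\le C\exp(Cx^{1/b})$ for fixed $b>0$. We get
\[
\|\omega\chi_j\eta_j\|_{G^s}\le C\nu_j^N\exp\Big(-\mu^\theta-c2^{jJ}+C2^{j/(s-\sigma)}+C\nu_j^{(1+\gamma)/s}\Big).
\]
By \eqref{eq:par} this is at most $C\exp(-c\nu_j^\theta)$, and the sum over $j$ tends to $0$ as $\lambda\to\infty$. In particular $\eta$ is smooth, and so is $v$ by ellipticity.

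Finally, $\|v/m\|$ and $\sup|m^{-1}P_{\beta+\eta}v|=\sup|m^{-1}P_{\beta+\eta}u|$ are both at most $\mu^Ne^{-\mu^\theta}$. Interior estimates on balls of radius $1/\mu$ give the pointwise bound for $v$.
\end{proof}

\subsection{Lower bounds for the nodal set}\label{ss:sign}

For a continuous function $w$, let $\mathcal S(w)$ be the supremum of $\sum r_i^{n-1}$ over finite disjoint families of balls $B_i\subset T$ of the following kind. Each $B_i$ contains two closed balls of radius $r_i$, with $w>0$ on one and $w<0$ on the other. This is a form of the sign certificates of \cite{O3}. Projecting $Z_w\cap B_i$ along the line through the two centers gives
\begin{equation}\label{eq:cert}
\HH^{n-1}(Z_w)\ge c\,\mathcal S(w).
\end{equation}
Moreover $\mathcal S$ is lower semicontinuous under uniform convergence.

\begin{lem}\label{le:sign}
For large $\lambda$, $\mathcal S(u+v)\ge c\lambda^{1+\eps\kappa_0}(\log\lambda)^{-2n-1}$.
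\end{lem}

\begin{proof}
On $dQ_\rho$ we have $c\le|\nabla\phi|\le CR$. By \eqref{eq:mass} there is $L$ such that the set $E=\{x\in dQ_\rho:L\le|\nabla\phi|<2L\}$ satisfies $L|E|\ge cR^{\kappa_0}/\log\lambda$. In particular $L\to\infty$. Put $G=\lambda L$ and $\ell=(\log\lambda)^2/G$. Choose at least $c|E|\ell^{-n}$ disjoint balls $B(y,\ell)$ with $y\in E$. On each of them, $\lambda\phi$ differs from its affine approximation at $y$ by $O(\lambda R^2\ell^2)=o(1)$.

Let $U=e^{-\lambda\phi}(u+v)$. By \eqref{eq:quasi} and the bound for $v$, we have $|U|\le C\mu^n$, and $|U|\ge c\mu^{-6n}$ at some point of $B(y,\mu^{-2})$. Start at that point. Whenever $|U|$ is at least twice as large at a point within distance $(\log\lambda)^{1/2}/G$, move there. After $O(\log\lambda)$ moves we stop at some $x_*\in B(y,\ell/2)$. The function $w(X)=(u+v)(x_*+X/G)/(u+v)(x_*)$ satisfies
\[
w(0)=1,\qquad|w(X)|\le3e^{\xi\cdot X}\quad\text{for }|X|\le(\log\lambda)^{1/2},
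\]
where $\xi=\nabla\phi(y)/L$ has length between $1$ and $2$.

Consider any sequence of such functions with $\lambda\to\infty$. Since $\lambda/G\to0$, a subsequence converges locally uniformly to an entire solution of $\dv(a_\infty\nabla w)=0$, with $a_\infty$ constant and positive definite. The two displayed conditions show that the limit is not constant. By Liouville's theorem it takes both signs.

It follows by contradiction that, for large $\lambda$ and with uniform constants, $B(x_*,C/G)$ contains two balls of radius $c/G$ on which $u+v$ has opposite signs. Hence
\[
\mathcal S(u+v)\ge c|E|\ell^{-n}G^{1-n}=c\lambda L|E|(\log\lambda)^{-2n}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:gev}}

To keep an eigenfunction under later perturbations, we make its eigenvalue simple.

\begin{lem}\label{le:simple}
Let $\beta\in C_c^\infty(\OO)$ be small, and let $u$ be a real eigenfunction for $\beta$ with eigenvalue $\lambda^2>0$. There is $\eta\in G_c^\sigma(\OO)$ such that, for small $t\ne0$, the problem for $\beta+t\eta$ has a simple eigenvalue tending to $\lambda^2$ as $t\to0$, with an eigenfunction tending uniformly to $u$.
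\end{lem}

\begin{proof}
On the real eigenspace, the quadratic forms $B_\eta(w)=\int\eta\cdot\mathcal T(w,w)$ with $\eta\in G_c^\sigma(\OO)$ form a linear space. We claim that it contains $\int Ww^2$ for every real $W\in C_c^\infty(\OO)$. By duality in finite dimensions, it suffices to show that if $\sum c_i\mathcal T(w_i,w_i)=0$ in $\OO$, for $w_i$ in the eigenspace, then $S=\sum c_iw_i^2$ vanishes in $\OO$.

In case (a) this is clear. In case (b), contract with $(I+\beta)/q$ and use $|\nabla w|_g^2=\frac12\Delta_gw^2+\lambda^2w^2$. We get
\[
-\tfrac12\Delta_gS+\tfrac2{n-2}\lambda^2S=0\quad\text{in }\OO .
\]
The left side is analytic on $S^n\setminus\supp\beta$, and every component of that set meets $\OO$. So the equation holds on $S^n$, and $S=0$.

Now take a nonzero $\chi\ge0$ in $C_c^\infty(\OO\cap\{u\ne0\})$, and let $W=u^{-2}\dv(u^2a\nabla\chi)$. For $w$ in the eigenspace, $f=w/u$ solves $\dv(u^2a\nabla f)=0$. So for a suitable $\eta$,
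\[
B_\eta(w)=\int Ww^2=2\int\chi u^2\,a\nabla f\cdot\nabla f .
\]
This form is nonnegative, and its kernel is $\R u$ by unique continuation.

By Rellich's theorem \cite[Chapter VII]{K}, the eigenvalue splits into branches analytic in $t$, with analytic orthonormal eigenfunctions. At $t=0$ these eigenfunctions $w_i$ diagonalize $B_\eta$, and the derivatives of the branches are $-B_\eta(w_i)$. Exactly one derivative is zero, and the corresponding $w_i$ is a multiple of $u$. That branch is simple for small $t\ne0$. The convergence is uniform by elliptic estimates.
\end{proof}

Let $\kappa=\eps\kappa_0/3$, which is $c_n(1-1/s)$ with $c_n=\kappa_0/60$. Take any $\eps_1>0$ so small that $\|\beta\|_{G^s}\le\eps_1$ implies $\|\beta\|_{C^1}<\eps_0$. Let $\mathcal X$ be the closure in $C^1$ of
\[
\mathcal X_0=\{\beta\in G_c^\sigma(\OO):\|\beta\|_{G^s}<\eps_1\}.
\]
It is a complete metric space. Its elements are smooth, are supported in $\overline\OO$, and satisfy $\|\beta\|_{G^s}\le\eps_1$.

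Call $\beta$ \emph{$j$-good} if it has a simple eigenvalue $\lambda^2>j^2$ whose eigenfunction $u$ satisfies $\mathcal S(u)>\lambda^{1+2\kappa}$. This is an open condition in $C^1$. Indeed, a simple eigenvalue and its eigenfunction vary continuously, the latter in the uniform norm, and $\mathcal S$ is lower semicontinuous.

The $j$-good elements are also dense in $\mathcal X$. Given $\beta\in\mathcal X_0$, apply Proposition \ref{pr:corr} and Lemma \ref{le:sign} with $\lambda$ large, and then Lemma \ref{le:simple} to $\beta+\eta$ and $u+v$. We obtain a $j$-good $\beta'\in C_c^\infty(\OO)$ with $\|\beta'-\beta\|_{G^s}$ as small as we wish. Convolution with a narrow $G_c^\sigma$ probability density changes $\beta'$ little in $C^1$ and does not increase its $G^s$ norm. This gives a $j$-good element of $\mathcal X_0$ close to $\beta$.

By Baire's theorem some $\beta\in\mathcal X$ is $j$-good for every $j$. It defines a $G^s$ potential in case (a) and a $G^s$ metric in case (b). These tend to $0$ and to $g_0$ in $C^\infty$ as $\eps_1\to0$. By \eqref{eq:cert}, the corresponding eigenfunctions satisfy
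\[
\HH^{n-1}(Z_{u_j})\ge c\lambda_j^{1+2\kappa}\ge h_j^{-1-\kappa},\qquad h_j=1/\lambda_j,
\]
for all large $j$.\qed

\begin{thebibliography}{DSZ}

\bibitem[Br]{Br} J. Br\"uning, \emph{\"Uber Knoten von Eigenfunktionen des Laplace--Beltrami-Operators}, Math. Z. \textbf{158} (1978).

\bibitem[DSZ]{DSZ} N. Dencker, J. Sj\"ostrand and M. Zworski, \emph{Pseudospectra of semiclassical (pseudo-)differential operators}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem[Do]{Do} R.-T. Dong, \emph{Nodal sets of eigenfunctions on Riemann surfaces}, J. Differential Geom. \textbf{36} (1992).

\bibitem[DF1]{DF} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. \textbf{93} (1988).

\bibitem[DF2]{DF2} H. Donnelly and C. Fefferman, \emph{Nodal sets for eigenfunctions of the Laplacian on surfaces}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[EG]{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

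\bibitem[He]{He} H. Hezari, \emph{Upper bounds on the size of nodal sets for Gevrey and quasianalytic Riemannian manifolds}, arXiv:2205.00398.

\bibitem[H1]{H1} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem[H2]{H2} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.

\bibitem[J]{J} L. Jin, \emph{Semiclassical Cauchy estimates and applications}, arXiv:1302.5363.

\bibitem[K]{K} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem[Li]{Li} L. Li, \emph{Upper bounds for nodal sets of Laplace eigenfunctions on Denjoy--Carleman manifolds}, arXiv:2611.37097.

\bibitem[L1]{L1} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}, Ann. of Math. \textbf{187} (2018).

\bibitem[L2]{L2} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}, Ann. of Math. \textbf{187} (2018).

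\bibitem[O1]{O1} OpenAI, \emph{Sharp nodal length on smooth surfaces}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, September 2026, github.com/openai/math.

\bibitem[O3]{O3} OpenAI, \emph{Power-law violations of Yau's nodal upper bound}, preprint, September 2026, github.com/openai/math.

\bibitem[RF]{RF} G. Roy-Fortin, \emph{Nodal sets and growth exponents of Laplace eigenfunctions on surfaces}, Anal. PDE \textbf{8} (2015); arXiv:1408.7101.

\end{thebibliography}
\end{document}
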